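\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{examp}[equation]{Example}
\newtheorem{quest}[equation]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\Ih}{\widehat{\mathfrak{I}}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HFc}{\mathit{HF}_{\mathrm{conn}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\gr}{gr}

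\title[Connected Floer homology and almost local equivalence]{Connected Heegaard Floer Homology of Sums with Seifert Spaces and the Almost Local Equivalence Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the connected Heegaard Floer homology of $Y\# Z$ from the connected complex of $Y$, where $Y$ is an arbitrary rational homology sphere and $Z$ is a linear combination of Seifert fibered spaces. The case $Y=S^3$ is a theorem of Dai. We also prove that the almost local equivalence group of Dai, Hom, Stoffregen, and Truong is free abelian, as is its knot Floer analogue. It follows that the quotient of the homology cobordism group by Seifert spaces has a $\Z^\infty$-summand.
\end{abstract}

\maketitle

\section{Introduction and Results}\label{sec:1}

Involutive Heegaard Floer homology \cite{HM} is one of the main tools for studying the homology cobordism group $\Theta^3_\Z$. It assigns an $\iota$-complex to a rational homology sphere $Y$ with a self-conjugate $\mathrm{spin}^c$-structure $\s$. The local equivalence class $h(Y,\s)$ of this complex is invariant under homology cobordism and additive under connected sum \cite{HMZ}. Adapting work of Stoffregen \cite{Sto}, Hendricks, Hom, and Lidman \cite{HHL} showed that each local class has a smallest representative, the connected complex. Its torsion homology, suitably shifted, is the connected Floer homology $\HFc(Y,\s)$. A tensor product of smallest representatives is rarely smallest, so $\HFc$ is hard to compute for connected sums.

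For sums of Seifert fibered spaces this computation was carried out by Dai. By \cite{DS}, the class of such a sum lies, up to shift, in a subgroup $\X$ with an explicit basis $X_1,X_2,\dots$. Dai \cite[Theorem 1.1]{Dai} reads off $\HFc$ from the coefficients in this basis.

Hendricks, Hom, Stoffregen, and Zemke later found homology spheres whose classes lie outside $\X$ \cite{HHSZ1}. They also showed that $\Theta^3_\Z/\Theta_{SF}$ has a $\Z^\infty$-subgroup \cite{HHSZ2}, where $\Theta_{SF}$ is the span of the Seifert fibered homology spheres. Both papers use the almost local equivalence group $\Ih$ of Dai, Hom, Stoffregen, and Truong \cite{DHST1}. The elements of $\Ih$ are classified, and some homomorphisms $\Ih\to\Z$ are known \cite{DHST1,Ros}. The group law has been computed on $\X$ \cite[Theorem 8.1]{DHST1} and on one further family \cite[Section 4]{HHSZ2}. The structure of $\Ih$ as a group was left open in \cite{DHST1}.

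We extend Dai's theorem in two directions. First, we allow one of the connected summands to be arbitrary. Second, we show that the basis $\{X_i\}$ extends to a basis of all of $\Ih$.

Our methods come from representation theory. We view the connected complex as an indecomposable summand; Lipshitz \cite{Lip} uses the same viewpoint in the Khovanov setting. The $X_i$ then behave like Dade's endotrivial modules \cite{Dade}, and this gives the first result. For the second we use groups of odd-dimensional indecomposable objects, analogous to those of Benson--Carlson \cite{BC} and Archer \cite{Ar} for dihedral $2$-groups. We simplify these groups by a sequence of moves. One move uses the Bernstein--Gelfand--Gelfand construction \cite{BGG}, and the termination argument is in the spirit of Newman's lemma \cite{New}.

\subsection{Statement of Results}
Let $\F=\Z/2\Z$ and $\omega=1+\iota$. We follow the conventions of \cite{Dai}. Thus $[-n]$ shifts gradings up by $n$, and $\T_g(k)$ is the tower $\F[U]/U^k$ with top element in grading $g$. If $|p-q|=m(2k-1)$ for an integer $m\ge0$, set
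\[
\mathcal H_k(p,q)=\bigoplus_{i=0}^{m-1}\T_{\max(p,q)-i(2k-1)}(k).
\]

Let $C$ be the connected complex of $h(Y,\s)$, and let $(E_k,d_k)$ be the $k$th page of its Bockstein spectral sequence. The commuting differentials $d_k$ and $\omega$ break $E_k$ into a direct sum of zigzags, called strings (see Section~\ref{sec:2.3}). Each string $N$ satisfies
\[
\dim H(N,d_k)+\dim H(N,\omega)=2.
\]
The \emph{bar} of $N$ is the pair $\{p,q\}$ of gradings of these two classes. An endpoint has \emph{type $\partial$} if it comes from $H(N,d_k)$, and \emph{type $\omega$} otherwise. We write $\B_k(Y,\s)$ for the multiset of bars in $E_k$.

Given $X=\sum_j c_jX_j$, put $s_k=\sum_{j>k}c_j(1-2j)$. For an endpoint $p$ of a bar in $\B_k$, define
\[
p^X=\begin{cases}p+s_k&\text{if $p$ has type $\partial$,}\\ p+s_{k-1}&\text{if $p$ has type $\omega$.}\end{cases}
\]

\begin{thm}\label{thm:main}
Let $(Y,\s)$ and $(Z,\mathfrak t)$ be rational homology spheres with self-conjugate $\mathrm{spin}^c$-structures. Suppose that $h(Z,\mathfrak t)=X[-d(Z,\mathfrak t)]$ with $X=\sum_jc_jX_j$. Then
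\[
\HFc(Y\#Z,\s\#\mathfrak t)\cong\bigoplus_{k\ge1}\ \bigoplus_{\{p,q\}\in\B_k(Y,\s)}\mathcal H_k(p^X,q^X)\,[-d(Z,\mathfrak t)+1].
\]
\end{thm}

The hypothesis on $Z$ holds for every linear combination of Seifert fibered rational homology spheres or almost-rational plumbed manifolds \cite{DS}. For $Y=S^3$, each $\B_k$ consists of one bar $\{0,0\}$ with an endpoint of each type. The formula becomes $\bigoplus_k\mathcal H_k(s_k,s_{k-1})[-d(Z,\mathfrak t)+1]$, which is \cite[Theorem 1.1]{Dai}.

\begin{cor}\label{cor:count}
For each $k$ there are integers $e\ge0$ and $n_1,\dots,n_l$, depending only on $k$ and $h(Y,\s)$, such that $\HFc(Y\#Z,\s\#\mathfrak t)$ has exactly $e+\sum_i|n_i+c_k|$ towers of length $k$ for every $Z$ as above.
\end{cor}

The proof of Theorem~\ref{thm:main} uses an invertibility property of the classes in $\X$. We show in Proposition~\ref{prop:sharp} that, up to shift, no other class has this property. The following result has no such restriction.

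\begin{thm}\label{thm:free}
The almost local equivalence group $\Ih$ is free abelian, and it has a basis containing the $X_i$. In particular, $\Ih\cong\Z^\infty$.
\end{thm}

\begin{cor}\label{cor:summand}
The group $\Theta^3_\Z/\Theta_{SF}$ has a direct summand isomorphic to $\Z^\infty$. Moreover, if the almost local class of a homology sphere $Y$ is not a linear combination of the $X_i$, then some homomorphism $\Theta^3_\Z\to\Z$ vanishes on $\Theta_{SF}$ and is nonzero on $Y$.
\end{cor}

The argument also applies to the group $\mathfrak K$ of knot-like complexes over $\F[U,V]/(UV)$ introduced in \cite{DHST2}.

\begin{thm}\label{thm:knots}
The group $\mathfrak K$ is isomorphic to $\Z^\infty$. In particular, if $\varepsilon(K)\neq0$, then some homomorphism from the smooth concordance group to $\Z$ is nonzero on $K$.
\end{thm}

We do not exhibit an explicit basis of $\Ih$, and we have no closed formula for $\HFc(Y\#Z)$ when neither summand lies in $\X$. We also do not determine the full local equivalence group $\I$, which is known to have $2$-torsion \cite{DHST1}.

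\begin{quest}
Is the quotient of $\I$ by its torsion subgroup free abelian?
\end{quest}

\medskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:2} collects background, and Section~\ref{sec:3} proves Theorem~\ref{thm:main}. In Section~\ref{sec:4} we introduce path diagrams and their groups. In Section~\ref{sec:5} we show that finite-rank subgroups of these groups are finitely generated. Section~\ref{sec:6} contains the remaining proofs and an example.

\section{Background}\label{sec:2}

\subsection{Connected Floer Homology}
Let $\K$ be the homotopy category of finitely generated, free, $\Q$-graded complexes over $\F[U]$, with grading-preserving maps. Let $K_k$ have generators $a,b$ with $\partial b=U^ka$. Every object of $\K$ is a sum of shifts of $\F[U]$ and of the $K_k$ with $k\ge1$. Each of these has endomorphism ring $\F$.

Let $\K^\iota$ be the category of objects of $\K$ equipped with an involution, with the equivariant morphisms of $\K$ as morphisms. Its Hom-sets are finite and its idempotents split, so the Krull--Schmidt theorem holds. We write $\one$ for $\F[U]$ with the trivial involution, and $C^*$ for the dual of $C$.

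An $\iota$-complex is an object of $\K^\iota$, graded by a coset of $\Z$, whose homology has rank one over $\F[U]$. A local map is a morphism which is an isomorphism on $U^{-1}H_*$. Two $\iota$-complexes are locally equivalent if there are local maps in both directions. The class $h(Y,\s)$ is that of $(\mathit{CF}^-(Y,\s),\iota)[-2]$, and connected sum corresponds to tensor product \cite{HMZ}. The complex $X_i$ has generators $\alpha,\iota\alpha$ in grading $0$ and $\beta=\iota\beta$ in grading $1-2i$, with $\partial\beta=U^i\omega\alpha$.

The connected complex is the image of a local self-map with maximal kernel. It depends only on the local class \cite[Proposition 3.10]{HHL}. With our normalization, $\HFc(Y,\s)$ is the torsion homology of the connected complex of $h(Y,\s)$, shifted by $[1]$.

An $\iota$-complex has exactly one indecomposable summand with nontorsion homology. We call this summand its \emph{core}.

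\begin{lem}\label{lem:core}
The connected complex of an $\iota$-complex is its core.
\end{lem}
\begin{proof}
The complex is locally equivalent to its core $C_0$, which we may take to be reduced ($\partial\equiv0\bmod U$). A local self-map of $C_0$ is not nilpotent in $\K^\iota$. Since $C_0$ is indecomposable, such a map is a homotopy equivalence. Since $C_0$ is reduced, it is an isomorphism of complexes. Hence $C_0$ is its own connected complex.
\end{proof}

\subsection{Almost Local Equivalence}\label{sec:2.2}
The group $\Ih$ is defined in \cite{DHST1} by imposing all identities involving $\iota$ only modulo $U$, with gradings normalized so that $d=0$. It receives a homomorphism $\widehat h$ from $\Theta^3_\Z$. If $C$ is a reduced almost $\iota$-complex, then $\iota$ induces an involution of $C/U$. Local maps between reduced complexes are chain maps which commute with these involutions.

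A \emph{standard complex} has generators $T_0,\dots,T_{2n}$. Each pair $T_{2i},T_{2i+1}$ is joined by an $\omega$-arrow, and each pair $T_{2i-1},T_{2i}$ is joined by a $\partial$-arrow weighted by a positive power of $U$. The arrows may point in either direction. We use three known facts.
\begin{enumerate}
\item Every class in $\Ih$ contains a standard complex \cite[Theorem 6.2]{DHST1}.
\item There is a homomorphism $\phi:\Ih\to\Z^\infty$ taking the $X_i$ to the standard basis \cite[Theorem 7.18]{DHST1}. The span of the $X_i$ is $\widehat h(\Theta_{SF})$ \cite{DS,DHST1}.
\item The group $\widehat h(\Theta^3_\Z)/\widehat h(\Theta_{SF})$ has infinite rank. This is what is established in the proof of \cite[Theorem 1.1]{HHSZ2}.
\end{enumerate}

\subsection{Spectral Sequences and Strings}\label{sec:2.3}
Let $C$ be a finitely generated free $\F[U]$-module with a differential, not necessarily graded. After localizing at the prime $(U)$, it splits into rank-one pieces and rank-two pieces $b\mapsto U^ja$ with $j\ge0$. The Bockstein page $E_k(C)$ is spanned by the rank-one pieces and the pieces with $j\geq k$. Its differential $d_k$ sends $b$ to $a$ on the pieces with $j=k$.

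These pages are functorial, with $E_0=C/U$ and $E_\infty=(H(C)/\text{torsion})/U$. There are K\"unneth isomorphisms $E_k(C\otimes C')\cong E_k(C)\otimes E_k(C')$, under which $d_k$ obeys the Leibniz rule. For $C\in\K^\iota$ and $k\ge1$, the differential $d_k$ has degree $2k-1$ and commutes with $\omega$. Its image has a basis given by the tops of the towers of length $k$ in $H_*(C)$.

Let $R=\F[\omega,d]/(\omega^2,d^2)$, graded by a torsion-free abelian group with $\deg\omega=0$ and $\deg d=\delta$. A \emph{string} is an $R$-module with a homogeneous basis forming a finite segment of the pattern
\[
\cdots\xleftarrow{\ d\ }\bullet\xrightarrow{\ \omega\ }\bullet\xleftarrow{\ d\ }\bullet\xrightarrow{\ \omega\ }\bullet\xleftarrow{\ d\ }\cdots,
\]
with no other arrows. A single vector is allowed.

\begin{lem}\label{lem:strings}
An indecomposable finite-dimensional graded $R$-module is free, or a string, or else $\delta=0$ and the module is acyclic for both $\omega$ and $d$.
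\end{lem}
\begin{proof}
Free modules are injective, so an indecomposable module $N$ which is not free has $\omega d=0$. It is then described by the two maps $\omega,d:N/\mathrm{rad}\,N\to\mathrm{rad}\,N$. Sorted by degree, these form a representation of a union of type $A$ quivers if $\delta\ne0$, and of Kronecker quivers if $\delta=0$. By the classical classification \cite[Chapter 4]{Ben}, the indecomposables are strings, apart from the Kronecker modules in which both maps are invertible.
\end{proof}

A string $N$ has $\dim H(N,d)+\dim H(N,\omega)=2$, with the two classes located at its ends. If $\delta=2k-1$ and these classes have gradings $p$ and $q$, then $dN$ has one generator at the top of each tower of $\mathcal H_k(p,q)$.

\section{Connected Homology}\label{sec:3}

Call an object of $\K^\iota$ \emph{induced} if it is a sum of shifts of the objects $K_k\otimes\F[\Z/2]$, where $\iota$ acts on the second factor. If $P$ is induced, then so is $C\otimes P$ for every $C$. Indeed, the map $c\otimes x\otimes g\mapsto gc\otimes x\otimes g$ removes the action on $C$, and $C\otimes K_k$ is a sum of shifts of various $K_j$.

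For an $R$-module $N$, define
\[
\mu(N)=H(dN,\omega).
\]
This vanishes on every module of the form $N\otimes\F[\Z/2]$, including free modules. For a string we have $\mu(N)=dN$.

\begin{lem}\label{lem:split}
Every object of $\K^\iota$ has the form $C'\oplus P$, where $P$ is induced and $\omega d_k=0$ on $E_k(C')$ for all $k\geq 1$.
\end{lem}
\begin{proof}
Suppose that $\omega$ is nonzero on $d_kE_k(C)$, and decompose $C$ in $\K$. For some shift of $K_k$ there are then an inclusion $f:K_k\to C$ and a projection $g:C\to K_k$ with $g\omega f=1$. The pairs $(f,\iota f)$ and $(g,g\iota)$ define equivariant maps
\[
K_k\otimes\F[\Z/2]\to C\to K_k\otimes\F[\Z/2].
\]
Their composite is the matrix $\left(\begin{smallmatrix}gf&g\iota f\\ g\iota f&gf\end{smallmatrix}\right)$ over $\F$, whose determinant is $g\omega f=1$. Hence $K_k\otimes\F[\Z/2]$ splits off. Repeat until no such $k$ remains.
\end{proof}

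In particular, if $C$ is a core, then $E_k(C)$ has no free summand and is a sum of strings. This justifies the definition of $\B_k$. It also shows that the tops of the length-$k$ towers of a core are given by $\mu(E_k(C))$.

Call an $\iota$-complex $D$ \emph{stably invertible} if $D\otimes D^*\cong\one\oplus P$ with $P$ induced. This property is preserved by tensor products, duals, and shifts.

\begin{lem}\label{lem:inv}
Each $X_k$ is stably invertible. If $C$ is a core and $D$ is stably invertible, then $C\otimes D$ is the sum of its core and an induced object.
\end{lem}
\begin{proof}
All torsion towers of $X_k\otimes X_k^*$ have length $k$. On $E_k(X_k\otimes X_k^*)$, the homologies of $d_k$ and $\omega$ are both one-dimensional and lie in grading zero. By Lemma~\ref{lem:strings}, this page is the sum of $\F$ and a free module, so $\mu$ vanishes on it. The summand $C'$ of Lemma~\ref{lem:split} therefore has no torsion towers, and so it is $\one$.

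Now write $C\otimes D=C'\oplus T$, where $C'$ is the core. Tensoring with $D^*$ gives
\[
(C'\otimes D^*)\oplus(T\otimes D^*)\cong C\oplus(\text{induced}).
\]
Since $C$ is indecomposable and $T\otimes D^*$ is torsion, Krull--Schmidt shows that $T\otimes D^*$ is induced. Then $T\otimes D^*\otimes D$ is induced, and so is its summand $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be the core of $h(Y,\s)$. Represent $X$ by a tensor product of the $X_j$ and their duals, and let $C'$ be the core of $C\otimes X$. By Lemma~\ref{lem:inv}, the tops of the length-$k$ towers of $C'$ are given by
\[
\mu(E_k(C'))\cong\mu(E_k(C)\otimes E_k(X)).
\]
Directly from the definition of $X_j$, we have
\[
E_k(X_j)=\begin{cases}\F\text{ in grading }0,&j<k,\\ W,&j=k,\\ (\F\text{ in grading }1-2j)\oplus\F[\Z/2],&j>k,\end{cases}
\]
where $W$ is the string $\alpha\xrightarrow{\omega}\omega\alpha\xleftarrow{d}\beta$. Thus $E_k(X)$ is the sum of $L=W^{\otimes c_k}[-s_k]$ and a module of the form $N'\otimes\F[\Z/2]$. Here negative powers denote duals. The second summand does not contribute to $\mu$, even after tensoring with $E_k(C)$.

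The homology $H(L,d)$ is one-dimensional in grading $s_k$. The homology $H(L,\omega)$ is one-dimensional in grading $s_k+c_k(1-2k)=s_{k-1}$. Let $N$ be a string in $E_k(C)$ with bar $\{p,q\}$. By the K\"unneth formula for $d$ and for $\omega$, the two homologies of $N\otimes L$ have total dimension two, and lie in gradings $p^X$ and $q^X$. By Lemma~\ref{lem:strings}, $N\otimes L$ is the sum of a free module and a single string with bar $\{p^X,q^X\}$. It therefore contributes $\mathcal H_k(p^X,q^X)$ to the homology of $C'$.

Sum over $N$ and $k$, and apply Lemma~\ref{lem:core}. The shift $[-d(Z,\mathfrak t)]$ comes from $h(Z,\mathfrak t)$, and the shift $[1]$ comes from the definition of $\HFc$.
\end{proof}

\begin{prop}\label{prop:sharp}
A core $D$ is stably invertible if and only if its class lies in $\X$ up to shift.
\end{prop}
\begin{proof}
Taking $C=\one$ in Lemma~\ref{lem:inv} shows that the core of a stably invertible complex is stably invertible. This proves the ``if'' direction.

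For the converse, we induct on the maximal length $k$ of a torsion tower of $D$. If there are no such towers, then $D$ is a shift of $\one$. Otherwise $E_{k+1}(D)$ is one-dimensional, so exactly one endpoint in $E_k(D)$ has type $\partial$. Choose $c$ so that tensoring with $W^{\otimes c}$ shrinks the bar containing this endpoint to a point.

Let $D'$ be the core of $D\otimes X_k^{\otimes c}$. It is stably invertible and has no towers of length greater than $k$. By the preceding proof, $E_k(D')$ is a shift of $\F\oplus N$, where $N$ is a sum of $d_k$-acyclic strings. Then $N$ is a summand of $E_k(D'\otimes D'^*)$, on which $\mu$ vanishes. Hence $d_kN=0$, and so $N=0$. Thus $D'$ has no towers of length $k$, and the inductive hypothesis applies to it.
\end{proof}

\section{Path Diagrams}\label{sec:4}

From now on, vector spaces are finite-dimensional, and a \emph{lattice} is a finitely generated free abelian group. Let $\Lambda$ be a totally ordered lattice. A $\Lambda$-\emph{filtration} of a graded space $V$ is a family $F_p=\bigoplus_{q\le p}V^q$ arising from some decomposition $V=\bigoplus_{q\in\Lambda}V^q$ into graded subspaces. Only the $F_p$ are part of the data. We write $F_{<p}=\sum_{q<p}F_q$ and $\gr V=\bigoplus_p F_p/F_{<p}$. Recall that any two filtrations can be split by a common decomposition.

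\subsection{Diagrams and Cores}

\begin{defn}
A \emph{shape} $\Sigma$ is a path with vertices $v_0,\dots,v_n$, listed from left to right, with a lattice $\Gamma_v$ at each vertex. Each edge is oriented and has type D, I, or F. A \emph{diagram} $M$ of shape $\Sigma$ consists of a $\Gamma_v$-graded space $M_v$ at each vertex, and the following data for each edge $v\to w$.
\begin{enumerate}
\item[(D)] The shape specifies $\Gamma_w=\Gamma_v$ and a degree $\delta\in\Gamma_v$. The data are a differential $d$ of degree $\delta$ on $M_v$ and a graded isomorphism $H(M_v,d)\cong M_w$.
\item[(I)] The shape specifies $\Gamma_w=\Gamma_v$. The data are an involution $\iota$ of degree zero on $M_v$ and a graded isomorphism $H(M_v,\omega)\cong M_w$.
\item[(F)] The shape specifies a totally ordered lattice $\Lambda$ and an isomorphism $\Gamma_w\cong\Gamma_v\oplus\Lambda$. The data are a $\Lambda$-filtration of $M_v$ and a graded isomorphism $\gr M_v\cong M_w$.
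\end{enumerate}
No compatibility is required between two edges with the same source. A morphism is a family of grading-preserving linear maps respecting all of the data.
\end{defn}

Tensor products are taken vertex by vertex, using $d\otimes1+1\otimes d$, the involution $\iota\otimes\iota$, and the tensor product filtration. The edge isomorphisms are given by $[x]\otimes[y]\mapsto[x\otimes y]$. The unit $\one$ has $\F$ in degree zero at each vertex. The dual $M^*$ has the transposed operators and the filtrations $(F_{<-p})^\perp$. The usual maps $\one\to M\otimes M^*\to\one$ are morphisms. The Krull--Schmidt theorem holds for diagrams.

Call $M$ \emph{admissible} if its end spaces $M_{v_0}$ and $M_{v_n}$ are one-dimensional. In any diagram, the parity of $\dim M_v$ is independent of $v$. An admissible diagram therefore has one indecomposable summand which is admissible, and all its other summands vanish at both ends. We call this summand the \emph{core}, and denote its isomorphism class by $[M]$. Let $G(\Sigma)$ be the set of these classes, with the operation $[M]+[N]=[M\otimes N]$.

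The next lemma is modeled on the proof in \cite{DHST1} that $\Ih$ is totally ordered.

\begin{lem}\label{lem:trivial}
Let $M$ and $N$ be admissible.
\begin{enumerate}
\item[(a)] If there are morphisms $M\to N$ and $N\to M$ which are nonzero at the same end, then $[M]=[N]$.
\item[(b)] We have $[M]\neq[\one]$ if and only if an end space of $M$ has nonzero degree, or some morphism $\one\to M$ or $M\to\one$ is nonzero at exactly one end.
\item[(c)] $G(\Sigma)$ is a torsion-free abelian group.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The morphisms induce maps between the cores. Neither composite is nilpotent, so both composites are isomorphisms.

(b) The ``if'' direction is clear, since an endomorphism of $\one$ is zero or the identity. For the converse, suppose that both end spaces have degree zero. Let $\rho(M)\subset\F\oplus\F$ be the set of pairs of end values of morphisms $\one\to M$.

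This is a composite of linear relations between the degree-zero parts of the $M_v$, one for each edge. Each of these relations has the form $\{(x,[x]):x\in Z\}$ for a subquotient $Z/B$. The corresponding relation for $M^*$ comes from $B^\perp/Z^\perp$, and so it is the annihilator of the relation for $M$. Taking annihilators commutes with composition of relations. Hence $\rho(M^*)=\rho(M)^\perp$.

Morphisms $\one\to M^*$ are the same as morphisms $M\to\one$. If $\rho(M)$ is the diagonal, then so is $\rho(M^*)$, and $[M]=[\one]$ by (a). Otherwise one of $\rho(M)$ and $\rho(M)^\perp$ contains $(1,0)$ or $(0,1)$.

(c) By (a), we have $[M\otimes M^*]=[\one]$. The conditions in (b) pass from $M$ to $M^{\otimes m}$ for all $m\ge1$.
\end{proof}

Let $\C$ be a full subcategory of diagrams which contains $\one$ and is closed under sums, summands, tensor products, and duals. The classes whose cores lie in $\C$ form a subgroup $G(\C)$ of $G(\Sigma)$. A \emph{modification} is an additive functor $\Phi$ from $\C$ to diagrams of another shape $\Sigma'$ such that:
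\begin{itemize}
\item $\Phi$ leaves the end spaces, and the maps between them, unchanged;
\item $\Phi(\one)\cong\one$, and $\Phi(M\otimes N)\cong\Phi(M)\otimes\Phi(N)$ for all cores $M$ and $N$ in $\C$.
\end{itemize}
By Lemma~\ref{lem:trivial}(b), every modification induces an \emph{injective} homomorphism $G(\C)\to G(\Sigma')$.

For example, suppose that $M_v$ carries a differential or filtration which is functorial in $M$ and compatible with tensor products. We can then replace $v$ by a \emph{detour} $v\to w\leftarrow v$. Both new edges carry the given structure, and each copy of $v$ keeps one of the old edges.

\subsection{Pure Subgroups}
A subgroup $H\subset G$ is \emph{pure} if $G/H$ is torsion-free. The equalizer of two homomorphisms into a torsion-free group is pure. The first application of this fact uses a version of the shift maps of \cite[Section 7]{DHST1}.

\begin{lem}\label{lem:pure1}
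For any D-edge $e$, the classes whose cores have zero differential on $e$ form a pure subgroup of $G(\Sigma)$. This subgroup is isomorphic to $G(\Sigma/e)$, where $\Sigma/e$ is the shape with $e$ contracted.
\end{lem}
\begin{proof}
Subdivide $e$ into two D-edges. There are two modifications, which put $d$ on the first or the second of these edges, and zero on the other. Both are fully faithful, so they take cores to cores. Their values at the middle vertex are $H(M_v,d)$ and $M_v$. They therefore agree on the class of a core exactly when $d=0$. The last statement is clear.
\end{proof}

Now let $v$ be the source of two edges. Suppose that one has type D, with differential $d$, and that the other has type D or I, with operator $d'$ or $\iota$. Define
\[
\theta=dd'+d'd\qquad\text{or}\qquad\theta=d+\iota d\iota,
\]
respectively. Then $\theta=0$ exactly when the two operators commute. Every power $\theta^{2^k}$ obeys the Leibniz rule on tensor products.

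In the first case $\theta$ commutes with $d$ and $d'$, and it is zero on both homologies. In the second case $\theta$ commutes with $\iota$, and
\[
\theta^2=d\theta+\theta d=y+\iota y\iota,\qquad\text{where }y=d\iota d\iota.
\]
Thus in both cases $\theta^2$ commutes with the two operators and is zero on the two homologies. It follows that $\theta^2$ extends by zero to a homogeneous endomorphism of $M$. If this endomorphism has nonzero degree, it is nilpotent. If not, Fitting's lemma shows that it becomes nilpotent after discarding a summand of $M$ supported at $v$. In particular, $\theta$ is nilpotent on every core.

Let $\C_k$ be the subcategory defined by $\theta^{2^k}=0$. On $\C_{k+1}$, the operator $\zeta=\theta^{2^k}$ is a differential which commutes with both of the operators at $v$.

\begin{lem}\label{lem:pure2}
Each $G(\C_k)$ is pure in $G(\Sigma)$.
\end{lem}
\begin{proof}
The group $G(\Sigma)$ is the increasing union of the $G(\C_k)$. It thus suffices to show that $G(\C_k)$ is pure in $G(\C_{k+1})$. Consider the two modifications of $\C_{k+1}$ given by the detours with differentials $\zeta$ and $0$. They agree on $\C_k$.

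Let $M$ be a core with $\zeta\ne0$. The second modification is fully faithful, so it produces a core with $M_v$ at the new middle vertex. The first produces a diagram whose space at that vertex has smaller dimension. The two resulting classes differ, so $G(\C_k)$ is the equalizer.
\end{proof}

\section{Operations on Diagrams}\label{sec:5}

The goal of this section is the following theorem.

\begin{thm}\label{thm:fg}
Suppose that $\Sigma$ has no I-edges, or has exactly one and this edge points to the left. Then every finite-rank subgroup of $G(\Sigma)$ is finitely generated.
\end{thm}

\subsection{Models}\label{sec:5.1}
Fix such a subgroup $A$, of rank $r\ge1$. A \emph{model} for $A$ is an embedding of $A$ into some $G(\Sigma)$, together with admissible diagrams $M^1,\dots,M^r$ whose classes lie in $A$ and form a basis of $A\otimes\Q$. The \emph{height} of a vertex is
\[
|v|=\sum_i\dim M^i_v\ge r.
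\]
Any modification defined on the $M^i$ and on the cores of all elements of $A$ produces a new model. Note that a pure subgroup containing all the $[M^i]$ contains $A$.

By Lemma~\ref{lem:pure1}, we may contract a D-edge whose differential vanishes on all the $M^i$, and we always do so. Thus \emph{D-edges strictly decrease height, while F-edges preserve it.}

Some of our constructions insert one D-edge for each nonzero differential of a spectral sequence, and the number of edges needed depends on the diagram. This causes no difficulty. Adding edges with zero differential gives a directed system of groups, and the construction embeds $A$ in their union. Each group of the system is pure in the union by Lemma~\ref{lem:pure1}. Hence any finite set of edges which suffices for the $M^i$ gives a model for $A$.

\begin{lem}\label{lem:commute}
Let $v$ be the source of a D-edge and of a second edge of type D or I. Then we can arrange one of the following.
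\begin{enumerate}
\item The height of $v$ decreases, and no other height changes.
\item The two operators at $v$ commute.
\item There is a detour at $v$ whose differential is nonzero on some $M^i$ and commutes with both operators.
\end{enumerate}
The commutation relations hold on the $M^i$ and on the cores of all elements of $A$.
\end{lem}
\begin{proof}
If $\theta$ is not nilpotent on some $M^i$, discard a summand supported at $v$ to obtain (1). Otherwise let $k$ be minimal such that all the $M^i$ lie in $\C_k$. By Lemma~\ref{lem:pure2}, $A\subset G(\C_k)$. If $k=0$, we have (2). If $k>0$, the detour given by $\theta^{2^{k-1}}$ yields (3).
\end{proof}

We will use the following normal form (compare \cite{Bar}). The differential in it need not preserve the filtration.

\begin{lem}\label{lem:normal}
Let $V$ be a graded space with a filtration and a homogeneous differential $d$. Then $V$ has a homogeneous basis which splits the filtration and consists of disjoint pairs $b,db$ together with unpaired cycles.
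\end{lem}
\begin{proof}
Let $B\subset Z$ be the boundaries and the cycles. The space $B\cong V/Z$ has two filtrations, one as a subspace and one as a quotient. Choose a basis splitting both, and a basis of $Z/B$ splitting its filtration. Lift the bases of $V/Z$ and $Z/B$ to $V$ and $Z$ without changing filtration levels.
\end{proof}

\subsection{Removing Peaks}
A \emph{peak} is a vertex which is the source of two edges. In this subsection all edges under consideration have type D or F. We give a move for each kind of peak $v$, and write $V=M_v$.

\medskip
\noindent\emph{Move FF.} Suppose that $V$ has two filtrations $F$ and $F'$. Replace the peak by
\[
\gr_FV\xrightarrow{\ \mathrm F\ }\gr_{F'}\gr_FV\cong\gr_F\gr_{F'}V\xleftarrow{\ \mathrm F\ }\gr_{F'}V.
\]
The isomorphism is the canonical one. Common splittings show that the construction is compatible with tensor products, so it is a modification.

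\medskip
\noindent\emph{Move DF.} Suppose that $V$ has a differential $d$ and a $\Lambda$-filtration $F$. For $\lambda,p\in\Lambda$, set
\[
E^\lambda_p=\frac{\{x\in F_p:dx\in F_{p+\lambda}\}+F_{<p}}{(F_p\cap dF_{<p-\lambda})+F_{<p}}.
\]
Then $d$ induces functorial differentials $d^\lambda:E^\lambda_p\to E^\lambda_{p+\lambda}$.

Choose a basis as in Lemma~\ref{lem:normal}. Define the \emph{gap} of a pair to be the level of $db$ minus the level of $b$. The page $E^\lambda$ is spanned by the unpaired vectors and the pairs of gap at most $\lambda$, and $d^\lambda$ cancels the pairs of gap $\lambda$. So if $\lambda_1>\dots>\lambda_m$ includes all the gaps, we can replace the peak by
\[
H(V,d)\xrightarrow{\ \mathrm F\ }\gr H(V,d)\xleftarrow{\ \mathrm D\ }E^{\lambda_m}\xleftarrow{\ \mathrm D\ }\cdots\xleftarrow{\ \mathrm D\ }E^{\lambda_1}=\gr V.
\]

Multiplying representatives gives chain maps $E^\lambda(V)\otimes E^\lambda(V')\to E^\lambda(V\otimes V')$. These are isomorphisms on the first page, and hence on every page by the K\"unneth formula. In particular, the K\"unneth isomorphism for $H(V\otimes V',d)$ is an isomorphism of filtered spaces. The move is therefore a modification. Since $d$ is nonzero on some $M^i$, at least one D-edge remains after contraction, and all the new vertices have height less than $|v|$.

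\medskip
\noindent\emph{Move DD.} Suppose that $V$ has two differentials $d$ and $d'$, of degrees $\delta$ and $\delta'$. We show that $v$ can be replaced by vertices of smaller height. Apply Lemma~\ref{lem:commute}. In case (1) we are done. In case (3) we obtain two peaks with commuting differentials, separated by a lower vertex. So it suffices to treat the case $dd'=d'd$.

On the projective line over $\F$, with coordinates $[s:t]$, consider the complex
\[
V\otimes\OO(-1)\xrightarrow{\ sd+td'\ }V\otimes\OO\xrightarrow{\ sd+td'\ }V\otimes\OO(1).
\]
Let $\mathcal E(V)$ be its middle homology modulo torsion. This is a vector bundle. On the chart $s=1$ it is $H(V[t],d+td')$ modulo torsion, and similarly on the chart $t=1$. The K\"unneth formula on the two charts shows that multiplication gives an isomorphism $\mathcal E(V)\otimes\mathcal E(V')\cong\mathcal E(V\otimes V')$.

The fiber of $\mathcal E(V)$ at $[1:0]$ is the last page $E_\infty$ of the Bockstein spectral sequence of $(V[t],d+td')$, which has $E_1=H(V,d)$. Likewise, the fiber at $[0:1]$ is the last page $E'_\infty$ of a spectral sequence with $E'_1=H(V,d')$.

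The bundle $\mathcal E(V)$ is a sum of line bundles $\OO(j)$. Let $F_p\mathcal E(V)$ be the sum of those with $j\ge-p$. This filtration is functorial, since $\mathrm{Hom}(\OO(j),\OO(j'))=0$ for $j>j'$. It is also compatible with tensor products. Its $p$th graded piece is canonically $Q_p\otimes\OO(-p)$ for a vector space $Q_p$. Restricting to the two points gives filtrations of $E_\infty$ and $E'_\infty$. The trivializations $s^{-p}$ and $t^{-p}$ identify both associated graded spaces with $Q=\bigoplus_pQ_p$. We replace the peak by
\[
H(V,d)=E_1\xrightarrow{\mathrm D}\cdots\xrightarrow{\mathrm D}E_\infty\xrightarrow{\ \mathrm F\ }Q\xleftarrow{\ \mathrm F\ }E'_\infty\xleftarrow{\mathrm D}\cdots\xleftarrow{\mathrm D}E'_1=H(V,d').
\]

To keep track of gradings, give $s$ and $t$ the degrees $-\delta$ and $-\delta'$. All of the constructions are then homogeneous, and $Q$ is graded by $\Gamma_v\oplus\Z$. The two trivializations shift the degree of $Q_p$ by $p\delta$ and $p\delta'$. We absorb these shifts into the lattice isomorphisms of the two F-edges. Every step is functorial and multiplicative, so this is a modification. Each new vertex is at most as high as one of the old neighbors of $v$, and so has height less than $|v|$.

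\begin{prop}\label{prop:peaks}
Given a subpath consisting of D- and F-edges, finitely many moves remove all peaks from its interior, without changing the spaces at its endpoints.
\end{prop}
\begin{proof}
Let $N$ be the maximal height of an interior peak. A \emph{plateau} is a maximal subpath of the given path whose vertices have height $N$ and whose edges have type F. It may be a single vertex. Choose a plateau $P$ containing a peak.

Move FF turns a pair of edges $\leftarrow\,\rightarrow$ into $\rightarrow\,\leftarrow$. Finitely many such moves remove all peaks from the interior of $P$. Suppose that $P$ has more than one vertex and that one of its ends is a peak. That peak has an outgoing D-edge, and Move DF shortens $P$ by one vertex. Continuing in this way, either $P$ ceases to contain a peak, or it becomes a single vertex with two outgoing D-edges. In the latter case Move DD removes it.

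Any peak created outside $P$ is a new vertex or the target of a D-edge leaving $P$, and so it has height less than $N$. We have thus reduced the number of plateaus containing a peak. The proposition follows by induction on this number and on $N$.
\end{proof}

\subsection{Removing the Involution}
On a tensor product, an I-edge has the operator $\omega\otimes1+1\otimes\omega+\omega\otimes\omega$. The last term prevents us from treating it as a D-edge. The next lemma removes this term at the cost of moving the I-edge one step to the right.

\begin{lem}\label{lem:slide}
Consider a subpath $u\xleftarrow{\mathrm I}v\to w$ whose second edge has type D or F. Let $\C$ consist of the diagrams in which $\iota$ preserves the differential or filtration of the second edge. Then replacing this subpath by
\[
M_u\xleftarrow{\ \mathrm D\ }M_v\longrightarrow M_w\xrightarrow{\ \mathrm D\ }H(M_w,\omega)\xleftarrow{\ \mathrm I\ }M_w
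\]
is a modification $\Phi$ of $\C$. Here $M_w$ has the induced involution, and both new D-edges have differential $\omega$.
\end{lem}
\begin{proof}
Only compatibility with tensor products needs proof. Let $M$ and $N$ be cores in $\C$. We claim that $N_v$ has a degree-zero operator $e$ which satisfies $e\omega+\omega e=\omega$ and respects the second edge, in the sense that it preserves the filtration or commutes with $d$.

For an F-edge, apply Lemma~\ref{lem:normal} to $\omega$, and let $e$ be the projection onto the span of the vectors $b$. For a D-edge, $N_v$ is a graded $R$-module. A summand acyclic for both operators would give a summand of $N$ supported at $v$, which is impossible. By Lemma~\ref{lem:strings}, $N_v$ is a sum of strings. On each string, take $e$ to be diagonal, with eigenvalue constant along $d$-arrows and changing along $\omega$-arrows. This proves the claim.

Let $\Theta=1+\omega\otimes e$ on $M_v\otimes N_v$. This is an involution respecting the second edge, and
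\[
\Theta(\omega\otimes1+1\otimes\omega)\Theta=\omega\otimes1+1\otimes\omega+\omega\otimes\omega.
\]
The induced map on $M_w\otimes N_w$ has the same form and satisfies the same identity. Both maps fix $x\otimes y$ whenever $\omega x=0$. They therefore induce the identity on the targets of the two new D-edges. Extending by the identity at all other vertices gives an isomorphism $\Phi(M)\otimes\Phi(N)\cong\Phi(M\otimes N)$.
\end{proof}

\begin{prop}\label{prop:involution}
If $A$ has a model with exactly one I-edge, and this edge points to the left, then $A$ has a model with no I-edges.
\end{prop}
\begin{proof}
Let $v$ be the source of the I-edge. We induct on $|v|$. By Proposition~\ref{prop:peaks}, we may assume that there are no peaks strictly to the right of $v$. The leftward edges in this part of the path descend from $v_n$, which has the minimal height $r$. They therefore have type F.

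If there is no D-edge to the right of $v$, then $\dim M_v=1$ for every admissible $M$. In this case $\iota=1$, and we contract the I-edge. Otherwise the path leaves $v$ by some rightward F-edges, followed by a rightward D-edge. We proceed in two steps.

\emph{Step 1: we eliminate these F-edges, if there are any.} Merge them into a single filtration $F$, indexed by the lexicographic product $\Lambda$ of their lattices. Write $V=M_v$ and $F'=\iota F$. Insert at $\gr_FV$ the detour given by $F'$, and apply Move DF to the peak this creates. The path from $v$ now begins
\begin{equation}\label{eq:before}
V\xrightarrow{\ \mathrm F\ }\gr_FV\xrightarrow{\ \mathrm F\ }J\xrightarrow{\ \mathrm D\ }H(J),\qquad J=\gr_{F'}\gr_FV=\bigoplus_{p,q\in\Lambda}J^{p,q}.
\end{equation}
The differential on $J$ is homogeneous for the bigrading, and it is nonzero on some $M^i$. The second filtration is induced by $\iota F$ on each $M^i$ and on the core of each element of $A$, because this condition passes to summands.

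On diagrams satisfying this condition, define
\[
F''_m=\sum_{p+q=m}F_p\cap F'_q.
\]
This filtration is functorial and is preserved by $\iota$. A common splitting of $F$ and $F'$ shows that it is compatible with tensor products. The same splitting shows that the natural map $\bigoplus_{p+q=m}J^{p,q}\to F''_m/F''_{<m}$ is an isomorphism. Let $\bar J$ denote $J$ with the bigrading $(p,q)$ collapsed to $p+q$. We obtain a modification which replaces \eqref{eq:before} by
\[
V\xrightarrow{\ \mathrm F\ }\bar J\xrightarrow{\ \mathrm D\ }H(\bar J)\xrightarrow{\ \mathrm F\ }H(J).
\]
The first filtration here is $F''$, and the last is the one defined by the grading $p$. Now apply Lemma~\ref{lem:slide} to the first edge. The source of the I-edge becomes a copy of $\bar J$. It has the same height as $v$, and it is the source of a rightward D-edge.

\emph{Step 2: we lower the height.} Apply Lemma~\ref{lem:commute} to the source of the I-edge. In case (1) its height drops. In cases (2) and (3), it is the source of a rightward D-edge whose differential commutes with $\iota$. Lemma~\ref{lem:slide} then moves the I-edge to a copy of the target of that edge, which has smaller height.

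In every case the new model has a single I-edge, pointing to the left, and the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
By Propositions~\ref{prop:involution} and \ref{prop:peaks}, the group $A$ has a model with no I-edges and no peaks. Every edge then lies on a directed path starting at one of the two ends. The ends have minimal height, so every edge has type F. An admissible diagram of such a shape is one-dimensional at each vertex, and it is determined up to isomorphism by its degrees. Hence $A$ embeds in the lattice $\bigoplus_v\Gamma_v$.
\end{proof}

\section{Examples and Applications}\label{sec:6}

We use Pontryagin's criterion: a countable torsion-free abelian group is free if all its finite-rank subgroups are finitely generated \cite[Theorem 19.1]{Fuchs}.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Let $S$ be a standard complex or a tensor product of standard complexes. For $m$ sufficiently large, its Bockstein spectral sequence gives a diagram
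\[
\mathsf D(S):\qquad H(E_1,\omega)\xleftarrow{\ \mathrm I\ }E_1\xrightarrow{\ \mathrm D\ }E_2\xrightarrow{\ \mathrm D\ }\cdots\xrightarrow{\ \mathrm D\ }E_m=E_\infty.
\]
Here $E_1=S/U$, and we forget the grading, so that all lattices are zero. Call this shape $\Sigma_m$. We have $\mathsf D(S\otimes S')\cong\mathsf D(S)\otimes\mathsf D(S')$. For a standard complex the end spaces are spanned by $T_{2n}$ and $T_0$, so all of these diagrams are admissible.

An almost local equivalence induces morphisms of diagrams in both directions which are nonzero at $E_\infty$. By Lemma~\ref{lem:trivial}(a) and fact (1) of Section~\ref{sec:2.2}, we obtain a homomorphism
\[
\Ih\longrightarrow\bigcup_mG(\Sigma_m).
\]

This homomorphism is injective. Indeed, let $S$ be a standard complex with $n>0$. After dualizing if necessary, we have $T_0=\omega T_1$. Then $T_0$ defines a morphism $\one\to\mathsf D(S)$ which is nonzero only at the right end. Hence $[\mathsf D(S)]\ne0$ by Lemma~\ref{lem:trivial}(b).

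By Lemma~\ref{lem:pure1}, any finite-rank subgroup of $\Ih$ lands in a single $G(\Sigma_m)$. It is therefore finitely generated by Theorem~\ref{thm:fg}. Since $\Ih$ is countable and torsion-free, it is free. Finally, fact (2) gives $\Ih=\mathrm{span}\{X_i\}\oplus\ker\phi$, and $\ker\phi$ is free because it is a subgroup of a free abelian group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:summand}]
By Theorem~\ref{thm:free} and fact (2), the group $\Ih/\widehat h(\Theta_{SF})$ is free. Its nonzero elements are detected by homomorphisms to $\Z$, which proves the second claim. The image of $\Theta^3_\Z/\Theta_{SF}$ in this group is free, and it has infinite rank by fact (3). A surjection onto a free abelian group splits, which proves the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
A reduced knot-like complex $C$ has two Bockstein spectral sequences, coming from $C/U$ and $C/V$. Both start at $C/(U,V)$ and end in a one-dimensional space. Together they form an admissible diagram with only D-edges, compatibly with tensor products. A local equivalence induces morphisms in both directions which are nonzero at the end coming from $C/U$. As above, we obtain a homomorphism from $\mathfrak K$ to a union of groups $G(\Sigma)$.

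Every class in $\mathfrak K$ contains a standard complex \cite[Section 6]{DHST2}. In a nontrivial standard complex, the first generator spans the last page for $C/U$ and meets exactly one arrow, which is a $U$-arrow. After dualizing if necessary, it is the target of this arrow. It then defines a morphism from $\one$ which is nonzero at exactly one end. The homomorphism is therefore injective, and $\mathfrak K$ is free by the same argument as before.

The rank of $\mathfrak K$ is infinite by \cite[Theorem 1.1]{DHST2}. The last claim holds because the concordance group maps to $\mathfrak K$, and a knot has trivial class exactly when $\varepsilon=0$ \cite[Section 2]{DHST2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
A bar whose endpoints have the same type is translated rigidly, so the number of towers it contributes does not depend on $Z$. Let $e$ be the total contribution of these bars. For a bar $\{p_i,q_i\}$ with $p_i$ of type $\partial$ and $q_i$ of type $\omega$, put $n_i=(p_i-q_i)/(2k-1)$. Then $p_i^X-q_i^X=(2k-1)(n_i+c_k)$.
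\end{proof}

\begin{examp}
Fix $0<x<y$, and let $C$ be the complex of \cite[Example 6.2]{Dai}, which is a core and does not lie in $\X$. It has generators $e_0,\iota e_0$ in grading $0$, generators $e_1,\iota e_1$ in grading $g=1-2x$, and a generator $e_2=\iota e_2$ in grading $g'=2-2x-2y$. The differential is given by $\partial e_1=U^x\omega e_0$ and $\partial e_2=U^y\omega e_1$. The following table lists the bars of $C$, with subscripts indicating types. The last column gives the number of towers of length $k$ in the connected homology of $C\otimes\sum_jc_jX_j$.
\[
\begin{array}{c|l|c}
&\B_k&\text{towers}\\ \hline
k<x&\{0_\partial,0_\partial\},\ \{g_\partial,g_\partial\},\ \{g'_\partial,g'_\omega\}&|c_k|\\
k=x&\{0_\partial,g_\partial\},\ \{g'_\partial,g'_\omega\}&|c_k|+1\\
x<k<y&\{0_\partial,0_\omega\},\ \{g_\partial,g_\omega\},\ \{g'_\partial,g'_\omega\}&3|c_k|\\
k=y&\{0_\partial,0_\omega\},\ \{g_\omega,g'_\omega\}&|c_k|+1\\
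k>y&\{0_\partial,0_\omega\}&|c_k|
\end{array}
\]
Thus tensoring with a nonzero element of $\X$ always increases the rank of the connected homology of $C$. For $x=1$ and $y=3$, the torsion homology of the connected complex of $C\otimes X_2$ is
\[
\T_{-3}(1)\oplus\T_0(2)\oplus\T_{-1}(2)\oplus\T_{-6}(2)\oplus\T_{-1}(3).
\]
A single summand $X_2$ has produced three towers of length two, whereas for $Y=S^3$ it produces only one.
\end{examp}

\end{document}
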